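\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{ques}[prop]{Question}
\newtheorem{defi}[prop]{Definition}

\def\CC{\mathbb{C}}\def\RR{\mathbb{R}}\def\ZZ{\mathbb{Z}}\def\PP{\mathbb{P}}
\def\cA{\mathcal{A}}\def\cD{\mathcal{D}}\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}\def\cO{\mathcal{O}}\def\cR{\mathcal{R}}
\def\cV{\mathcal{V}}\def\cW{\mathcal{W}}\def\cX{\mathcal{X}}
\def\db{\bar\partial}\def\lra{\longrightarrow}\def\virt{^{\mathrm{vir}}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\im}{im}

\title{Poincar\'e classes are Bauer-Furuta invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the Bauer-Furuta invariant of every compact complex surface, K\"ahler or not, is the class of an explicit quadratic map built from the cohomology of line bundles. The formula holds in families and equivariantly, and it is algebraic for projective surfaces. It lifts the theorem of Chang and Kiem on Poincar\'e and Seiberg-Witten invariants from homology to stable homotopy.
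\end{abstract}
\maketitle

\section{Introduction}

Chang and Kiem \cite{CK}, completing work of D\"urr, Kabanov and Okonek \cite{DKO}, showed that the Seiberg-Witten invariants of a smooth projective surface are virtual intersection numbers on its Hilbert schemes of divisors. The Seiberg-Witten equations carry more information than these numbers. Our aim is to describe the stable homotopy class of the equations themselves by complex geometry (Theorem \ref{main} below). The main tool is a deformation of the monopole map which replaces its quadratic terms by their harmonic parts.

In 1994, Witten \cite{Wi} found that the equations decouple on a K\"ahler surface $X$. For the $Spin^c$-structure given by a line bundle $L$, a solution is a holomorphic section of $L$ or of $K\otimes L^{-1}$, where $K$ is the canonical bundle. After perturbation by a holomorphic 2-form, a solution is a factorization of that form under the product
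\begin{equation}\label{petri}
H^0(L)\otimes H^0(K\otimes L^{-1})\lra H^0(K).
\end{equation}
This picture was developed by Donaldson \cite{Do}, Brussee \cite{Br} and Friedman-Morgan \cite{FM}, and on non-K\"ahler surfaces by Biquard \cite{Bi} and D\"urr \cite{Du}. Okonek and Teleman \cite[Theorem 4.5]{OT1} compared the gauge theoretic virtual classes of irreducible monopoles and of divisors. In 2007, the Poincar\'e invariants were defined in \cite{DKO} by an algebraic virtual class on the Hilbert scheme $Hilb^\gamma_X$ of divisors of class $\gamma$. Their equality with the Seiberg-Witten invariants was reduced there, through the classification of surfaces, to one calculation, which Chang and Kiem carried out by cosection localization.

Meanwhile Furuta \cite{Fur} and Bauer-Furuta \cite{BF} showed that the monopole map defines an equivariant stable cohomotopy class. This \emph{Bauer-Furuta invariant} is strictly finer than the Seiberg-Witten invariant \cite{Bau}. It includes the reducible solutions and needs no chamber. So it makes sense when $b_+=0$, and it retains the $Pin(2)$-symmetry of a spin structure. It is also defined for families \cite{Sz,BK}, for group actions \cite{Ba1} and for real structures \cite{Ba2}. For K\"ahler surfaces, Baraglia \cite{Ba1} calculated the cohomological equivariant invariants from the groups $H^i(L)$. Celeste \cite{Ce} calculated the cohomological invariants of families with $b_1=0$ in which $L$ stays holomorphic and the numbers $h^i(L)$ are constant.

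We can now describe the formula. Suppose for the moment that $\gamma=c_1(L)$ is of type $(1,1)$. Represent the cohomology of the Poincar\'e bundle by a complex of vector bundles
\[ E^0\stackrel{d}{\lra}E^1\stackrel{d}{\lra}E^2 \]
over $Pic^\gamma(X)$. Represent the cup product, which is dual to \eqref{petri}, by a bundle map $m:H^2(\cO_X)\otimes E^0\to E^2$, and put $m_\alpha=m(\cdot,\alpha)$. With any Hermitian metrics, define $f_E:E^0\oplus E^2\to E^1\oplus H^2(\cO_X)\oplus\RR$ by
\begin{equation}\label{intromap}
f_E(\alpha,\beta)=\big(d\alpha+d^*\beta,\ -m_\alpha^*\beta,\ \delta+|\alpha|^2-|\beta|^2\big).
\end{equation}
Here $\delta$ is twice the degree function on $Pic^\gamma(X)$ plus a constant; it can be dropped if $X$ is K\"ahler. We call the stable cohomotopy class of $f_E$ the \emph{Poincar\'e class}. The general definition is in \S\ref{sec3}.

\begin{theo}\label{main}
The Poincar\'e class equals the Bauer-Furuta invariant for every compact complex surface. The same is true for every smooth family of such surfaces over a closed manifold, equivariantly for any compact Lie group of holomorphic and antiholomorphic symmetries.
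\end{theo}

When $b_1>0$, both sides are defined using an invariant choice of base points (\S\ref{sec3.1}). There is no other hypothesis. The surfaces may be of class VII, the cohomology of $L$ may jump, and $\gamma$ may be of type $(1,1)$ on some fibers only. The $Pin(2)$-symmetry is treated in Proposition \ref{pin}. For regular surfaces the result takes a closed form.

\begin{coro}\label{regular}
Let $L$ be a holomorphic line bundle on a compact complex surface with $b_1=0$. Its Bauer-Furuta invariant is represented by the map
\begin{gather*}
H^0(L)\oplus H^0(K\otimes L^{-1})\lra H^1(L)\oplus H^0(K)\oplus\RR,\\
(s,s')\longmapsto(0,\ ss',\ |s|^2-|s'|^2).
\end{gather*}
This holds equivariantly as in Theorem \ref{main}, and $Pin(2)$-equivariantly if $L^2\cong K$.
\end{coro}

For a K3 surface and $L=\cO_X$ we recover the Hopf map (see \cite{BF,Bau}). For a surface of degree $n$ in $\PP^3$ and $L=\cO(a)$ with $0\le a\le n-4$, we get the Hopf construction on the multiplication of forms of degrees $a$ and $n-4-a$ in four variables.

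For projective surfaces the metrics can be removed from \eqref{intromap}. This gives an algebro-geometric construction of the Bauer-Furuta invariant.

\begin{theo}\label{alg}
Let $X$ be a smooth projective surface over a field $k\subset\CC$, with a line bundle $L$ and, if $b_1>0$, a rational point. The Bauer-Furuta invariant of $(X(\CC),L)$ is the complex realization of an explicit morphism in $\mathbb{A}^1$-homotopy theory, given by a diagram of smooth $\mathbb{G}_m$-varieties over $k$. If $k=\RR$, this holds equivariantly for complex conjugation.
\end{theo}

Passing to homology, we extend the theorem of \cite{CK} to non-projective surfaces and to families. The precise statement is \eqref{swp}.

\begin{theo}\label{num}
The Poincar\'e and Seiberg-Witten invariants agree for every compact complex surface with $b_+>0$. They also agree, in the K\"ahler chamber, for smooth projective families as in \S\ref{sec3.4}.
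\end{theo}

The proof of Theorem \ref{main} has two parts. First we scale the non-harmonic part of the quadratic terms in the curvature equation to zero. Witten's decoupling argument survives this deformation. The usual pointwise bound on the spinor does not, and we replace it by an $L^2$ bound coming from the positivity of the degree of a divisor. We arrive at the map \eqref{intromap} for the Dolbeault complex. Second, we show by rotating a mapping cone that the class of \eqref{intromap} is invariant under quasi-isomorphisms. In both parts compactness rests on adding to a section the adjoint of a map that annihilates it, which is the mechanism behind the cosections of Kiem and Li \cite{KL}. We use neither the classification of surfaces nor the existence theorem for vortices.

We prove that the morphism in Theorem \ref{alg} is independent of choices only after realization and stabilization. Its construction makes sense over any field, which suggests the following.

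\begin{ques}
Does it define an invariant in $\mathbb{G}_m$-equivariant motivic stable cohomotopy that is compatible with reduction modulo $p$?
\end{ques}

\section{Localized stable cohomotopy classes}\label{sec2}

This section recalls the finite dimensional approximation of \cite[\S2]{BF}, in the localized form familiar from the Leray-Schauder degree. See also \cite{OT2,BK}.

Let $G$ be a compact Lie group and $T$ a $G$-manifold. Let $l:\cV\to\cW$ be an equivariant family of Fredholm operators between Hilbert bundles over $T$. Ours will come from elliptic operators and bundles of finite rank. Near any compact invariant subset of $T$ there is an invariant subbundle $W\subset\cW$ of finite rank with $W+\im l=\cW$. Put $V=l^{-1}(W)$, so that $\ind l=V-W$. We write $\pi^0_{G,c}(T;\ind l)$ for the group of equivariant stable homotopy classes of fiberwise pointed maps $S^V\to S^W$ with compact support in $T$.

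\begin{defi}
An equivariant fiber preserving map $f=l+c:U\to\cW$ on an invariant open set $U\subset\cV$ is \emph{admissible} if $c$ is continuous, every point has a neighborhood whose image under $c$ is relatively compact, and the zero locus of $f$ is compact.
\end{defi}

Choose a closed bounded invariant neighborhood $\Omega\subset U$ of the zero locus such that $c(\Omega)$ is relatively compact. Then $f|_\Omega$ is proper, so $|f|\ge\epsilon>0$ on $\partial\Omega$. Take $W$ so large that the orthogonal projection $p_W$ satisfies $|c-p_Wc|<\epsilon/2$ on $\Omega$. The map of pairs
\begin{equation}\label{approx}
l+p_Wc:(\Omega\cap V,\partial\Omega\cap V)\lra(W,W-0)
\end{equation}
defines, by excision, a class $[f]\in\pi^0_{G,c}(T;\ind l)$. Enlarging $W$ changes \eqref{approx} by a suspension and a linear homotopy.

\begin{prop}\label{degree}
The class $[f]$ has the following properties.
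\begin{enumerate}
\item It depends only on $f$ near the zero locus. Shrinking $T$ is compatible with extension by zero.
\item An admissible map over $T\times[0,1]$ has the same class at both ends, the index bundles being identified by the homotopy of the linear parts.
\item If $c$ takes values in a closed invariant subbundle $\cW'$ with $\cW'+\im l=\cW$, then $f$ and its restriction $U\cap l^{-1}(\cW')\to\cW'$ have the same class. In particular, taking the product with a linear isomorphism preserves the class.
\item If $V_0$ is an invariant summand of $\cV$ of finite rank, we may regard the total space of $V_0$ as the base. This changes neither the group nor the class.
\end{enumerate}
\end{prop}
\begin{proof}
Between two choices of $\Omega$ the norm $|f|$ is bounded below, so \eqref{approx} has no zeros there for large $W$. This gives (1). For (2), carry out the construction over $T\times[0,1]$. For (3), choose $W\subset\cW'$. In (4), the map \eqref{approx} is the same in both descriptions.
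\end{proof}

Suppose that $G=S^1$ acts trivially on $T$ and freely on the zero locus, and that $T$ and $\ind l$ are oriented. Choose $\Omega$ with free action. Then \eqref{approx} is a section of a vector bundle over $(\Omega\cap V)/S^1$ and has a localized Euler class $e$ in the homology of its zero locus. Let $u$ be the first Chern class of the line bundle of weight one, and let
\[ sw_j(f)\in H_*(T,\ZZ) \]
be the image of $u^j\cap e$. Proposition \ref{degree} holds for $sw_j$, with the same proof, as long as the action on all zero loci is free. For the monopole map with a perturbation that avoids reducibles, the $sw_j$ are the Seiberg-Witten invariants in the chamber of that perturbation (\cite{OT2}, \cite[\S\S2--3]{BK}).

\section{Poincar\'e classes}\label{sec3}

In this section we define the Poincar\'e class and show that every finite rank model of the Dolbeault complex computes it. We then obtain models from coherent sheaf theory.

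\subsection{The Picard space}\label{sec3.1}
Let $\cX\to B$ be a smooth fiber bundle over a closed manifold. We assume that the fibers $X$ are compact connected complex surfaces with smoothly varying complex structure. Let $L$ be a smooth complex line bundle on $\cX$ with fiberwise Chern class $\gamma$. Let $G$ be a compact Lie group acting on $L\to\cX\to B$ and containing the scalars $S^1$. Each element is either holomorphic on the fibers and linear on $L$, or antiholomorphic and antilinear. Elements of the second kind act antilinearly on all complex bundles below. If $b_1(X)>0$, we fix an invariant section of $\cX\to B$, as in the definition of the Bauer-Furuta invariant of a family \cite[\S2]{BK}.

Take an invariant fiberwise Hermitian metric. By \cite{Ga}, it has a unique conformal multiple of volume one whose fundamental form satisfies $\partial\db\omega=0$. We use this metric, which is again smooth and invariant. We need the following standard facts (\cite{LT}, \cite[IV.2]{BHPV}).
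\begin{itemize}
\item The elliptic operator $\square=i\Lambda\db\partial$ on real functions has the constants as kernel and the functions of mean zero as image.
\item The integral $\int_Xi\Lambda F$ of the Chern curvature of a holomorphic line bundle is independent of its metric, and is nonnegative if the bundle has a nonzero section.
\item The numbers $q=h^1(\cO_X)$ and $p_g=h^2(\cO_X)$ are topological, and $b_1$ is $2q$ or $2q-1$. Accordingly $b_+$ is $2p_g+1$ or $2p_g$.
\end{itemize}
Let $H\to B$ be the bundle of harmonic $(0,2)$-forms. These are the conjugates of the holomorphic 2-forms, and the fiber of $H$ is $H^2(\cO_X)$. Let $\Pi$ be the orthogonal projection of $\Omega^{0,2}\oplus\Omega^0_\RR$ onto $H\oplus\RR$.

Fix an invariant metric on $L$ and a real number $\tau$. Let $\kappa$ be a positive constant multiple of $i\Lambda$, to be specified in \S\ref{sec4}, and define degrees by $\int_X\kappa(F)$. For a unitary connection $A$ on $L|_X$ put
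\[ \mu(A)=\kappa(2F_A-F_K)-\tau,\qquad \delta(A)=\int_X\mu(A). \]
If $F_A^{0,2}=0$, then $A$ defines a holomorphic bundle $L_A$, and $\delta(A)=2\deg L_A-\deg K-\tau$. With $c_0=|\tau|+\max_B|\deg K|$, positivity of the degree and Serre duality give
\begin{equation}\label{degbound}
\begin{aligned}
H^0(L_A)\ne0&\ \Longrightarrow\ \delta(A)\ge-c_0,\\
H^2(L_A)\ne0&\ \Longrightarrow\ \delta(A)\le\deg K-\tau\le c_0.
\end{aligned}
\end{equation}

Fix an invariant connection $A_0$. Let $\cA\to B$ be the space of fiberwise unitary connections $A_0+a$ with $d^*a=0$, modulo the harmonic maps $X\to S^1$ equal to $1$ at the base point. Define
\[ P=\{A\in\cA\,|\,(1-\Pi)(F_A^{0,2},\mu(A))=0\}. \]
The linear part of this equation is $\lambda(a)=(1-\Pi)(\db a^{0,1},2\kappa(da))$.

\begin{lemm}\label{pic}
On coclosed imaginary 1-forms, $\lambda$ is surjective onto $\ker\Pi$. The map $a\mapsto[a^{0,1}]$ is an isomorphism $\ker\lambda\cong H^1(\cO_X)$.
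\end{lemm}
\begin{proof}
Let $g,g'$ be real functions. Adding $\db(g+ig')$ to $a^{0,1}$ adds $\db g-\partial g+i\,dg'$ to $a$. This preserves $\db a^{0,1}$ and adds $-2\square g$ to $i\Lambda da$. Hence there is a $g$, unique up to a constant, which gives the second component of $\lambda$ any prescribed value. There is then a $g'$, unique up to a constant, which achieves $d^*a=0$. Since $\db\Omega^{0,1}=H^\perp$, both assertions follow.
\end{proof}

Thus $P\to B$ is a bundle of torsors under $Pic^0(X)$. Moreover
\begin{equation}\label{split}
\cA=P\times_B\cR,
\end{equation}
where $\cR$ is the orthogonal complement of $\ker\lambda$ in $\ker d^*$, and $\lambda:\cR\to\ker\Pi$ is an isomorphism. The section $\nu=\Pi F_A^{0,2}$ of $H$ does not depend on $A$. Over a zero of $\nu$, the fiber of $P$ is $Pic^\gamma(X)$.

An element of $\ker\lambda$ has $\int_X\kappa(da)=0$ if and only if $d^+a=0$, that is, if and only if it is harmonic. Let $T\to B$ be the usual bundle of tori $H^1(X,\RR)/H^1(X,\ZZ)$ of gauge theory. If $b_1$ is even, it follows that $P\cong T$ and that $\delta$ is constant on the fibers. If $b_1$ is odd, then $P\cong T\times\RR$ with $\delta$ as the second coordinate. In both cases
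\[ P_0=\{A\in P\,|\,\nu=0,\ |\delta(A)|\le c_0\} \]
is compact. From now on $N$ is an invariant open neighborhood of $P_0$ in $P$, which we shrink when necessary.

\subsection{Petri complexes}\label{sec3.2}
The name refers to the analogy between \eqref{petri} and the Petri map of a curve.

\begin{defi}
A \emph{Petri complex} over $N$ is a graded Hermitian $G$-bundle $E$ in degrees $-1,0,1,2$, together with an equivariant map $d$ of degree one and an equivariant map $m:H\otimes E^0\to E^2$, such that
\begin{enumerate}
\item[(P1)] $d^2\alpha=m(\nu,\alpha)$ for all $\alpha\in E^0$;
\item[(P2)] at every point where $\nu=0$, we have $d^2=0$, the map $m$ descends to cohomology, and $m_\alpha:H\to h^2(E)$ is surjective for all nonzero $\alpha\in h^0(E)$.
\end{enumerate}
Its \emph{Poincar\'e map} $f_E:E^0\oplus E^2\to E^{-1}\oplus E^1\oplus H\oplus\RR$ is
\[ f_E(\alpha,\beta)=\big((d+d^*)(\alpha+\beta),\ \nu-m_\alpha^*\beta,\ \delta+|\alpha|^2-|\beta|^2\big). \]
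\end{defi}

The basic example is the Dolbeault complex $\cE^i=\Omega^{0,i}(L)$ over $P$, with $d=\db_A$ and $m(\eta,\alpha)=\eta\alpha$. Here $m_\alpha^*\beta=\Pi(\bar\alpha\beta)$. Condition (P1) holds because $F_A^{0,2}=\nu$ on $P$. Condition (P2) holds because the Serre dual of $m_\alpha$ is the injective map $\alpha:H^0(K\otimes L_A^{-1})\to H^0(K)$. We complete forms of even degree in $L^2_4$ and forms of odd degree in $L^2_3$, but the adjoints and norms in $f_\cE$ are those of $L^2$. Every Petri complex of infinite rank below is built from $\cE$ and bundles of finite rank, using maps with values in smooth forms.

\begin{lemm}\label{zeros}
We have $f_E(\alpha,\beta)=0$ if and only if $\nu=0$, both $\alpha$ and $\beta$ are harmonic, one of them vanishes, and $|\alpha|^2-|\beta|^2=-\delta$. If $h^i(E)\cong H^i(L_A)$ for $i=0,2$ wherever $\nu=0$, then $f_E$ is admissible. The same holds for a homotopy of such complexes.
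\end{lemm}
\begin{proof}
At a zero we have $d^*\alpha=0$, $d\alpha=-d^*\beta$ and $\nu=m_\alpha^*\beta$. By (P1),
\[ -|d\alpha|^2=\langle d^2\alpha,\beta\rangle=\langle\nu,m_\alpha^*\beta\rangle=|\nu|^2. \]
So $\nu=0$, both $\alpha$ and $\beta$ are harmonic, and $m_\alpha^*\beta=0$. If $\alpha\ne0$, then (P2) gives $\beta=0$. The converse is clear.

At a zero, $\delta<0$ forces $h^0(E)\neq0$ and $\delta>0$ forces $h^2(E)\ne0$. By \eqref{degbound}, the zeros lie over $P_0$ and satisfy $|\alpha|^2+|\beta|^2=|\delta|\le c_0$. They form a compact set; in infinite rank this follows from the elliptic estimate for $d+d^*$.
\end{proof}

\subsection{Models of finite rank}\label{sec3.3}

\begin{defi}
A \emph{model} is a Petri complex $E$ over $N$, of finite rank and in degrees $0,1,2$, with equivariant maps $\phi_i:E^i\to\cE^i$ taking values in smooth forms, such that
\begin{enumerate}
\item[(M1)] $\db\phi_1=\phi_2d$;
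\item[(M2)] wherever $\nu=0$, the map $\phi$ is a quasi-isomorphism of complexes, and $\phi_2m(\eta,\alpha)-\eta\,\phi_0\alpha$ is $\db$-exact for all $\eta\in H$ and $\alpha\in E^0$.
\end{enumerate}
\end{defi}

Note that (M2) implies (P2).

\begin{lemm}\label{exist}
Models exist.
\end{lemm}
\begin{proof}
Near $P_0$ choose invariant finite rank subbundles $E^0\subset\cE^0$ and $E^2\subset\cE^2$ of smooth forms which span the cokernels of $\db^*\db$ and $\db\db^*$. Let $J^0$ and $J^2$ be their $L^2$-orthogonal complements. Then $\db$ is injective on $J^0$ and $\db^*$ is injective on $J^2$. The two images are orthogonal where $\nu=0$. So after shrinking $N$, the Fredholm operator $\db+\db^*$ is injective on $J^0\oplus J^2$. The orthogonal complement of its image is a bundle of finite rank,
\[ E^1=\{e\in\cE^1\,|\,\db^*e\in E^0,\ \db e\in E^2\}, \]
and consists of smooth forms by ellipticity.

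Put $d=\db$ on $E^1$, and let $\phi_1,\phi_2$ be the inclusions. Then (M1) holds. For $\alpha\in E^0$, define $d\alpha$ and $\phi_0\alpha$ by the unique solution of
\begin{equation}\label{phi0}
\db\phi_0\alpha=d\alpha+\db^*\beta',\qquad d\alpha\in E^1,\quad \phi_0\alpha-\alpha\in J^0,\quad\beta'\in J^2.
\end{equation}
The compression of $\db\db^*$ to $J^2$ is injective and has index zero. Hence $\cE^2=E^2\oplus\db\db^*J^2$ on smooth forms. Let $r$ be the projection onto the first summand, and put $m(\eta,\alpha)=r(\eta\,\phi_0\alpha)$. Applying $r\db$ to \eqref{phi0} gives (P1).

Where $\nu=0$, applying $(1-r)\db$ to \eqref{phi0} gives $\beta'=0$. So $\phi$ is an injective chain map there, and
\[ \cE=\phi(E)\oplus[J^0\to\db J^0]\oplus[\db^*J^2\to\db\db^*J^2]. \]
The last two summands are acyclic, and $1-r$ takes exact values. This proves (M2).
\end{proof}

\begin{prop}\label{invariance}
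For every model, $[f_E]=[f_\cE]$ in $\pi^0_{G,c}(P;\ind(\db+\db^*)-H-\RR)$.
\end{prop}
\begin{proof}
For $0\le\theta\le\pi/2$, let $C_\theta^n=E^{n+1}\oplus E^n\oplus\cE^n$, with
\begin{align*}
d(x,e,v)&=(-dx,\ de+\cos\theta\,x,\ \db v+\sin\theta\,\phi x),\\
m(\eta,(x,e,v))&=(0,\ m(\eta,e),\ \eta v).
\end{align*}
On $C^0_\theta$, condition (M1) gives $d^2(x,e,v)=(0,d^2e,\db^2v)$. So (P1) holds. Where $\nu=0$, the complex $C_\theta$ is the mapping cone of $(\cos\theta,\sin\theta\,\phi):E\to E\oplus\cE$. By its long exact sequence, the chain map
\[ \zeta:C_\theta\lra\cE,\qquad\zeta(x,e,v)=\cos\theta\,v-\sin\theta\,\phi e \]
is a quasi-isomorphism. By (M2), $\zeta$ commutes with $m$ modulo exact forms. So (P2) holds, and by Lemma \ref{zeros} the maps $f_{C_\theta}$ form an admissible homotopy.

At the two ends we have orthogonal sums
\[ C_0=\cE\oplus\mathrm{Cone}(1_E),\qquad C_{\pi/2}=E\oplus\mathrm{Cone}(\phi), \]
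compatible with $d$ and $m$. Both cones are acyclic over $P_0$. After shrinking $N$, the operator $d+d^*$ is an isomorphism from the even to the odd part of each cone. Multiply the quadratic terms in the cone variables by $t\in[0,1]$. This does not move the zero locus, since these variables vanish on it for every $t$. At $t=0$ we obtain the product of $f_\cE$, respectively $f_E$, with a linear isomorphism. Now apply Proposition \ref{degree}.
\end{proof}

The linear parts of these homotopies identify $E^0-E^1+E^2$ with $\ind(\db+\db^*)$ over $N$. This identification is induced by $\phi$ and does not involve $m$. It is the one used in the statement.

\begin{defi}
The \emph{Poincar\'e class} of $(\cX/B,L)$ is the class $[f_E]$ of any model.
\end{defi}

\subsection{Holomorphic models}\label{sec3.4}
When $\nu$ vanishes identically, only the effect of $m$ on cohomology matters.

\begin{lemm}\label{flat}
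Suppose $\nu=0$. Let $E^0\to E^1\to E^2$ be a complex of Hermitian $G$-bundles of finite rank over $N$, with an equivariant fiberwise quasi-isomorphism $\phi$ to the smooth Dolbeault complex. Let $m$ be any equivariant map inducing the cup product $H\otimes H^0(L_A)\to H^2(L_A)$ at each point. Then $[f_E]$ is the Poincar\'e class.
\end{lemm}
\begin{proof}
The map $(\db,\phi_2):\cE^1\oplus E^2\to\cE^2$ is surjective. Let $(r_1,r_2)$ be its right inverse of minimal Sobolev norm. Then $m'(\eta,\alpha)=r_2(\eta\,\phi_0\alpha)$ makes $E$ a model. Condition (P2) holds along the segment from $m$ to $m'$, so Lemma \ref{zeros} gives an admissible homotopy.
\end{proof}

Now let $G=S^1$ and consider two situations.
\begin{enumerate}
\item[(A)] $B$ is a point.
\item[(B)] $\cX\to B$ is a smooth morphism of connected smooth projective varieties. Either it has an algebraic section along which $L$ is trivial, or $q=0$ and $L$ is algebraic.
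\end{enumerate}
In (B), $\nu$ comes from the $(0,2)$-part of $c_1(L)\in H^2(\cX,\CC)$, which restricts to a flat section of the bundle with fiber $H^2(X,\CC)$. So in both cases $\nu$ vanishes everywhere or nowhere. If it vanishes nowhere, there are no divisors of class $\gamma$ and all the invariants of $f_E$ are zero. Assume $\nu=0$. Then $P$ is the relative Picard variety. It carries a Poincar\'e bundle $\cL$, normalized along the section (or equal to $L$), whose fiberwise Dolbeault complex is $\cE$. We write $\pi$ for projections with fiber $X$.

There is a holomorphic bundle of affine spaces $p:\tilde P\to P$ with Stein total space. In the projective case we take a Jouanolou torsor \cite{Jo}, which is an affine variety, and put $S=\tilde P$. Otherwise we take
\[ \tilde P=H^1(X,\CC)/H^1(X,2\pi i\ZZ)\cong(\CC^*)^{b_1}\lra Pic^0(X)\cong P, \]
which is surjective because $H^1(X,\CC)\to H^1(\cO_X)$ is \cite[IV.2]{BHPV}. In either case fix a smooth section $\iota$ of $p$. In the second case let $S\subset\tilde P$ be a relatively compact Stein open set containing $\iota(P_0)$.

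\begin{lemm}\label{hol}
Over $S$, the object $p^*R\pi_*\cL$ is represented by a complex $E^0\to E^1\to E^2$ of holomorphic vector bundles, and the cup product by a holomorphic map $m:H\otimes E^0\to E^2$. These can be taken algebraic in the projective case. For any such data and any Hermitian metrics, $[f_{\iota^*E}]$ is the Poincar\'e class.
\end{lemm}
\begin{proof}
The object is perfect of amplitude $[0,2]$. So it has such a resolution on an affine variety, and by Cartan's Theorems A and B on a relatively compact Stein open subset of a Stein manifold. The cohomology sheaves of $R\pi_*\cO$ are locally free, so this object splits over $S$. We get a morphism $H[-2]\to R\pi_*\cO$, and hence $H\otimes E\to E[2]$, in the derived category. Vector bundles on $S$ have no higher cohomology, so the latter is represented by a chain map. Its only component is $m$.

The sheaves of smooth sections of $p^*\cE$ form a complex of fine sheaves, which receives a natural morphism from $p^*R\pi_*\cL$. By fineness this morphism is represented by a chain map $\phi:E\to p^*\cE$. By base change, $\phi$ is a quasi-isomorphism on each fiber. Now pull back by $\iota$ and apply Lemma \ref{flat}.
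\end{proof}

\section{A proof of Theorem \ref{main}}\label{sec4}

By Proposition \ref{invariance}, it remains to deform the monopole map to $f_\cE$. We do this by three admissible homotopies, and then treat the $Pin(2)$-symmetry.

The $Spin^c$-structure defined by $L$ has spinors $\psi=(\alpha,\beta)\in\cE^0\oplus\cE^2$. Its Dirac operator, divided by $\sqrt2$, has the same symbol and the same dependence on $A$ as $\db_A+\db_A^*$. So it equals $\db_A+\db_A^*+\Theta$ for an equivariant complex linear bundle map $\Theta$ independent of $A$. The Clifford algebra of a Hermitian surface is pointwise that of the K\"ahler case \cite[Chapter 7]{Mo}. Hence, after rescaling the spinor and choosing the constant in $\kappa$, the monopole map perturbed by a multiple of $\tau\omega$ is
\[ \Phi(A,\alpha,\beta)=\big(\db_A\alpha+\db_A^*\beta+\Theta\psi,\ \ F_A^{0,2}-\bar\alpha\beta,\ \ \mu(A)+|\alpha|^2-|\beta|^2\big). \]
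Here $A\in\cA$, the source is completed in $L^2_4$ and the target in $L^2_3$. In this section $|\cdot|$ is the pointwise norm and $\|\cdot\|$ the $L^2$ norm.

The Bauer-Furuta invariant is the class $[\Phi]$ over $T$. It is independent of the metrics and of $\tau$. By \eqref{split} and Proposition \ref{degree} (4), we may take $P$ as the base.

For the first two homotopies, it suffices to bound $\psi$ in $L^\infty$ on the zero locus. Indeed, the curvature equations then bound $F_A^+$ in $L^\infty$. This bounds the non-harmonic part of $A-A_0$ in $L^p_1$ for all $p<\infty$, and elliptic bootstrapping bounds the solution in every Sobolev norm, as in \cite[\S3]{BF}. Since $T$ is compact, so is the zero locus.

\begin{lemm}\label{step1}
Replacing $\Theta$ by $t\Theta$, for $0\le t\le1$, gives an admissible homotopy.
\end{lemm}
\begin{proof}
At a zero, the Dirac operator sends $\psi$ to $\sqrt2(1-t)\Theta\psi$. Applying its adjoint gives a spinor bounded pointwise by a multiple of $|\psi|+|\nabla_A\psi|$. The Weitzenb\"ock formula and the curvature equations give
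\[ \tfrac12\Delta|\psi|^2+|\nabla_A\psi|^2+c|\psi|^4\le C\big(|\psi|^2+|\psi||\nabla_A\psi|\big) \]
with uniform constants $c,C>0$. Absorb the gradient term and evaluate at a maximum of $|\psi|$.
\end{proof}

Next put $\Pi_t=\Pi+t(1-\Pi)$ and
\[ \Phi_t(A,\alpha,\beta)=\big(\db_A\alpha+\db_A^*\beta,\ \ F_A^{0,2}-\Pi_t(\bar\alpha\beta),\ \ \mu(A)+\Pi_t(|\alpha|^2-|\beta|^2)\big). \]
The map $\Phi_1$ is the one reached in Lemma \ref{step1}.

\begin{prop}\label{step2}
The maps $\Phi_t$, for $0\le t\le1$, form an admissible homotopy.
\end{prop}
\begin{proof}
At a zero of $\Phi_t$ we have
\[ -\|\db_A\alpha\|^2=\langle\db_A\alpha,\db_A^*\beta\rangle=\langle F_A^{0,2},\bar\alpha\beta\rangle=\|\Pi(\bar\alpha\beta)\|^2+t\|(1-\Pi)(\bar\alpha\beta)\|^2. \]
So all terms vanish. Therefore $\db_A\alpha=0$, $\db_A^*\beta=0$, $F_A^{0,2}=0$ and $\Pi(\bar\alpha\beta)=0$. Now $\alpha$ and $\bar\beta$ are holomorphic sections of $L_A$ and $K\otimes L_A^{-1}$. Their product is a holomorphic 2-form, so $\bar\alpha\beta=\Pi(\bar\alpha\beta)=0$, even when $t=0$. Hence $\alpha=0$ or $\beta=0$.

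Suppose $\alpha\ne0$. Integrating the last equation and using \eqref{degbound}, we get
\[ \|\alpha\|^2=-\delta(A)\le c_0. \]
The same equation gives, at every point,
\[ \mu(A)=-t|\alpha|^2-(1-t)\|\alpha\|^2\le0. \]
So $i\Lambda F_A\le C$ with $C$ independent of $t$ and of the fiber. Since $\alpha$ is holomorphic,
\[ \square|\alpha|^2=i\Lambda F_A\,|\alpha|^2-|\partial_A\alpha|^2\le C|\alpha|^2. \]
By the local maximum principle \cite[Theorem 9.20]{GT}, a nonnegative subsolution of $\square-C$ is bounded by a constant times its integral. The constant is uniform over the compact base $B$. Thus $\sup|\alpha|^2\le C'c_0$.

Suppose $\beta\neq0$. Then $\|\beta\|^2=\delta(A)\le c_0$ and $\mu(A)\ge0$. So $i\Lambda(F_K-F_A)$ is bounded above, and the same argument applies to the section $\bar\beta$ of $K\otimes L_A^{-1}$.
\end{proof}

Finally write a connection as $A+a$ with $A\in P$ and $a\in\cR$, as in \eqref{split}. The component of $\Phi_0$ in $\ker\Pi$ is $\lambda(a)$, which vanishes only for $a=0$. Replacing $a$ by $ta$ in the other components therefore does not move the zero locus. At $t=0$ these components are
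\[ \big(\db_A\alpha+\db_A^*\beta,\ \ \nu-\Pi(\bar\alpha\beta),\ \ \delta(A)+\|\alpha\|^2-\|\beta\|^2\big)=f_\cE(\alpha,\beta). \]
So we have reached the product of $f_\cE$ with the isomorphism $\lambda:\cR\to\ker\Pi$. All three homotopies are $G$-equivariant. By Propositions \ref{degree} and \ref{invariance},
\[ [\Phi]=[\Phi_1]=[\Phi_0]=[f_\cE]=[f_E]. \]
This proves Theorem \ref{main}.

\medskip

Suppose now that there is an isometry $L^2\cong K$ which $G$ preserves up to constant factors. Take $\tau=0$, and let $A_0$ be induced by the Chern connection of $K$. Then $\nu=0$. The monopole map has the further symmetry $j$, called charge conjugation, and $G$ and $j$ generate a compact group $\hat G\supset Pin(2)$. On spinors, $j$ is the antilinear Hodge star of Serre duality, with signs chosen so that it interchanges $\db$ and $\db^*$. It interchanges $\cE^0$ and $\cE^2$, and acts by $-1$ on $A-A_0$ and on self-dual forms.

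\begin{prop}\label{pin}
Let $E$ be any model constructed as in Lemma \ref{exist} with $E^2=jE^0$. Then $f_E$ is $\hat G$-equivariant and represents the $\hat G$-equivariant Bauer-Furuta invariant.
\end{prop}
\begin{proof}
Both $\Theta$ and $\Pi$ commute with $j$. So the three homotopies above give $[\Phi]=[f_\cE]$ equivariantly for $\hat G$. The bundle $E^1$ is $\hat G$-invariant. By Proposition \ref{degree} (3), we may restrict $f_\cE$ to $V=(\db+\db^*)^{-1}(E^1)$.

The bundle $V$ is complementary to $J^0\oplus J^2$, so the orthogonal projection $V\to E^0\oplus E^2$ is an equivariant isomorphism. Its inverse is $(\phi_0,r^*)$. For $\phi_0$ this is \eqref{phi0} with $\beta'=0$. For $\beta\in E^2$, we have $r^*\beta-\beta\in J^2$ and $r^*\beta\perp\db\db^*J^2$. Hence $\db^*r^*\beta$ lies in $E^1$, and it equals $d^*\beta$. Therefore
\[ f_\cE(\phi_0\alpha,r^*\beta)=\big(d\alpha+d^*\beta,\ -m_\alpha^*\beta,\ \delta+\|\phi_0\alpha\|^2-\|r^*\beta\|^2\big). \]
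This differs from $f_E$ only in the norms used in the last component. Linear interpolation of their squares is equivariant, and it is admissible by the proof of Lemma \ref{zeros}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{regular}]
Here $P$ is a point, and we choose $\tau$ so that $\delta=0$. In Lemma \ref{exist} take $E^0$ and $E^2$ to be the harmonic spaces. Then $E^i=H^i(L)$, $d=0$ and $m_\alpha^*\beta=\bar\alpha\beta$. Put $s=\alpha$ and $s'=\bar\beta$, and identify $H$ with $H^0(K)$ by $\eta\mapsto-\bar\eta$. Now apply Theorem \ref{main} and Proposition \ref{pin}.
\end{proof}

\section{Proofs of Theorems \ref{alg} and \ref{num}}\label{sec5}

Both proofs use the model $E$ over $S$ given by Lemma \ref{hol}.

\subsection{An algebraic construction of the Poincar\'e class}
Under the hypotheses of Theorem \ref{alg}, we can take $S$, $E$ and $m$ to be defined over $k$. Put
\[ V=E^0\oplus(E^2)^\vee,\qquad W=E^1\oplus H^\vee, \]
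where $\mathbb{G}_m$ acts with weight one on $E$ and trivially on $H$. Give $W\oplus W^\vee$ the quadratic form $Q(w,w')=w'(w)$. Define $x:V\to W\oplus W^\vee$ by
\[ x(\alpha,\xi)=(w,w'),\qquad w=(d\alpha,\,-\xi\circ m_\alpha),\qquad w'=(\xi\circ d,\,0). \]
Then $Q(x)=\xi(d^2\alpha)=0$. By (P2), the zero set of $x$ is the union of
\[ Z_+=\{(\alpha,0)\,|\,d\alpha=0\}\quad\text{and}\quad Z_-=\{(0,\xi)\,|\,\xi\circ d=0\}. \]
So the open sets $U_\pm=V-Z_\pm$ cover $V-0$, and $U_+\cap U_-=\{x\ne0\}$. Let
\[ Y=\{(v,y)\in V\oplus(W\oplus W^\vee)\,|\,Q(y)=0,\ Q(x(v)+y)=1\}. \]
Every class in $(W\oplus W^\vee)/\langle x\rangle$ which pairs to $1$ with $x$ has exactly one isotropic representative. Hence $Y\to U_+\cap U_-$ is a torsor under the vector bundle $x^\perp/\langle x\rangle$, and so an $\mathbb{A}^1$-equivalence. The $W$-component of $x(v)+y$ is a morphism $g:Y\to W-0$. We obtain a map of diagrams of smooth $\mathbb{G}_m$-varieties
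\[ (U_+\leftarrow Y\to U_-)\ \lra\ (S\leftarrow W-0\to S). \]
In the $\mathbb{A}^1$-homotopy category over $S$ \cite{MV}, the homotopy pushout on the left is $V-0$. The one on the right is the fiberwise unreduced suspension of $W-0$. This gives the morphism
\begin{equation}\label{motivic}
V-0\lra\Sigma_S(W-0).
\end{equation}

\begin{proof}[Proof of Theorem \ref{alg}]
Pass to complex points and choose Hermitian metrics. Let $\dagger$ denote the antilinear identification of a bundle with its dual. Then $y=(w'^\dagger,w^\dagger)/|x|^2$ is a section of $Y$, along which $g=w+w'^\dagger/|x|^2$. Since $w\perp w'^\dagger$, this map is linearly homotopic in $W-0$ to $w+w'^\dagger$.

Choose $\tau$ so that $\delta=0$. With $\xi=\beta^\dagger$ and $H$ identified with $H^\vee$ by $\dagger$, we have
\[ f_E=(w+w'^\dagger,\ |\alpha|^2-|\xi|^2). \]
This map sends $U_+$ into the complement of the ray $0\times\RR_{\ge0}$ in $W\oplus\RR$, and $U_-$ into the complement of $0\times\RR_{\le0}$. These two complements are fiberwise contractible. They cover $(W\oplus\RR)-0$ and intersect in $(W-0)\times\RR$. Hence $f_E:V-0\to(W\oplus\RR)-0$ is the induced map of homotopy pushouts, that is, the realization of \eqref{motivic}. Since $S\to P$ is a homotopy equivalence, Lemma \ref{hol} and Theorem \ref{main} give the first assertion.

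If $k=\RR$, average the metrics, the section $\iota$ and the chain map $\phi$ over complex conjugation. The averaged $\phi$ induces the same isomorphisms on fiber cohomology. The whole argument is then equivariant for $G=O(2)$.
\end{proof}

\subsection{Poincar\'e invariants}
We are in situation (A) with $b_+>0$, or in situation (B), and we may assume $\nu=0$. Let $\rho:Hilb^\gamma_{\cX/B}\to P$ be the natural proper map. For a non-projective surface, $Hilb$ denotes the Douady space of divisors. Each of its connected components is compact and projective \cite[Theorem 1]{Fuj}.

If $b_1$ is even, let $M=Hilb^\gamma_{\cX/B}$, and take $\tau$ so large that $\delta<0$ on $P$. For K\"ahler metrics this defines the K\"ahler chamber.

If $b_1$ is odd, the Douady space may have infinitely many components. The degree is pluriharmonic on $P$, so it is constant on each component. It is also proper on $P$ and nonnegative on divisors, so only finitely many components lie below a given degree. Let $M$ be the union of the components of degree at most $n$, for any real $n\ge\deg K$. Take $\tau$ slightly larger than $2n-\deg K$. Then $M=\rho^{-1}\{\delta<0\}$ and, by \eqref{degbound},
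\begin{equation}\label{choice}
H^0(L_A)=0\ \text{ if }\delta(A)=0,\qquad H^2(L_A)=0\ \text{ if }\delta(A)\ge0.
\end{equation}

Let $\cD$ be the universal divisor over $M$. The virtual tangent bundle of the obstruction theory of \cite{DKO} is $T\virt=T_B+R\pi_*\cO_\cD(\cD)$. By Siebert's formula \cite[Theorem 4.6]{Si}, the virtual class is
\begin{equation}\label{siebert}
[M]\virt=\big\{c(T\virt)^{-1}\cap c_*(M)\big\}_{\mathrm{rk}\,T\virt}.
\end{equation}
Here $c_*(M)=c(T_U)\cap s(M,U)$ is Fulton's class, which is independent of the embedding of $M$ in a manifold $U$ \cite[Example 4.2.6]{Ful}. For non-projective $X$ we take \eqref{siebert} as the definition. We work in Borel-Moore homology, where these constructions apply to complex spaces \cite[\S19.2]{Ful}.

Write $\cO(\cD)=\cL\otimes\cO(1)$ and $u=c_1(\cO(1))$. The Poincar\'e invariants are the classes $\rho_*(u^j\cap[M]\virt)$. Let $SW_j$ be the Seiberg-Witten invariants, in the chamber above if $b_1$ is even. We use the orientation given by the complex structures of $P$ and $H$, normalized as usual so that the empty divisor counts as $+1$. Theorem \ref{num} is the assertion that
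\begin{equation}\label{swp}
SW_j=\rho_*(u^j\cap[M]\virt)\ \in\ H_*(P,\ZZ)=H_*(T,\ZZ)\qquad\text{for all }j\ge0.
\end{equation}

We first present $M$ as a zero locus. Related presentations appear in \cite{Liu,GhT}. Let $\PP(E^0)$ be the bundle of lines over $S\cap\{\delta<0\}$. Since $E$ computes $R\pi_*\cL$ after any base change, $\tilde M=M\times_PS$ is the zero scheme of the tautological section $s=(d,0)$ of $E^1(1)\oplus H$. By (P2), the map
\[ \sigma=(d,-m):E^1(1)\oplus H\lra E^2(1) \]
is surjective on an open neighborhood $U$ of $\tilde M$. Since $\sigma(s)=0$, the section $s$ lies in the vector bundle $\cF=\ker\sigma|_U$. Let $U_0$ be the part of $U$ over the smooth section $\iota$. The zero locus of $s|_{U_0}$ is $M$.

\begin{lemm}\label{chart}
The localized Euler class of $(\cF,s)|_{U_0}$ is $[M]\virt$.
\end{lemm}
\begin{proof}
By \cite[\S\S14.1, 19.2]{Ful}, the localized Euler class of $(\cF,s)$ is the component of
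\[ c(\cF)\cap s(\tilde M,U)=c(T_U-\cF)^{-1}\cap c_*(\tilde M) \]
of complex dimension $\mathrm{rk}(T_U-\cF)$. Let $T_p$ be the relative tangent bundle of $p$. On $\tilde M$ we have
\[ T_U=T_p+T_B+R^1\pi_*\cO+E^0(1)-\cO,\qquad \cF=E^1(1)+H-E^2(1). \]
Hence
\[ T_U-\cF=T_p+T_B+R\pi_*\cO(\cD)-R\pi_*\cO=T_p+T\virt. \]

Embed $M$ in a projective space $\PP$. As $\tilde M\to M$ is smooth, there is an exact sequence of cones
\[ 0\lra T_U|_{\tilde M}/T_p\lra C_{\tilde M/U\times\PP}\lra p^*C_{M/\PP}\lra0. \]
Taking Segre classes gives $c_*(\tilde M)=c(T_p)\cap p^*c_*(M)$. By \eqref{siebert}, the localized Euler class of $(\cF,s)$ is therefore $p^*[M]\virt$. Intersecting with the submanifold $U_0$ inverts $p^*$, and it takes this class to the localized Euler class of the restriction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{num}]
Let $f_E'$ be the restriction of $f_{\iota^*E}$ to a neighborhood of the compact set
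\[ \{\beta=0,\ d\alpha=0,\ |\alpha|^2=-\delta>0\}, \]
which is a circle bundle over $M$. We claim that $SW_j=sw_j(f'_E)$.

Suppose $b_1$ is even. Since $\delta<0$, none of the homotopies in \S\ref{sec3} and \S\ref{sec4} has a zero with $\alpha=\beta=0$. So they preserve $sw_j$, and the claim follows from Lemma \ref{zeros}.

Suppose $b_1$ is odd. Then $b_+=2p_g$, so $H\ne0$. Restrict each homotopy to the interior of a neighborhood $\Omega$ of its zero locus as in \S\ref{sec2}, and subtract from it one sufficiently small nonzero $\eta\in H$. The homotopies remain admissible. At $\alpha=\beta=0$ their $H$-component is $-\eta$, so the action on the zeros is free. The monopole map is proper \cite[\S3]{BF}, so all zeros of $\Phi-\eta$ lie in $\Omega$. Hence $SW_j$ is computed by $f_{\iota^*E}-\eta$ near the zeros of $f_{\iota^*E}$. By Lemma \ref{zeros} and \eqref{choice}, these zeros form the disjoint union of the circle bundle above and $\{\alpha=\beta=0,\ \delta=0\}$. Near the second set, $d+d^*$ is injective by \eqref{choice}, so $f_{\iota^*E}-\eta$ has no zeros there. Near the first set we may let $\eta$ go to zero. This proves the claim.

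Near the zeros of $f'_E$, the quotient of $E^0\oplus E^2$ by $S^1$ is the total space of $E^2(1)$ over $U_0\times\RR_{>0}$, the last coordinate being $|\alpha|$. Evaluation at $\alpha$ identifies $E^i(1)$ with $E^i$ and so gives it a metric. In these terms $f'_E$ is the section
\[ \big(s,\ \sigma^*\beta,\ \delta+|\alpha|^2-|\beta|^2\big)\quad\text{of}\quad\cF\oplus\cF^\perp\oplus\RR. \]
The map $\sigma^*:E^2(1)\to\cF^\perp$ is a complex linear isomorphism. So the last two components vanish transversally along $\{\beta=0,\ |\alpha|^2=-\delta\}\cong U_0$, and they induce its complex orientation. The localized Euler class of $f'_E$ is therefore that of $(\cF,s)|_{U_0}$, which is $[M]\virt$ by Lemma \ref{chart}. The line bundle of weight one is $\cO(1)$. This proves \eqref{swp}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba1} D. Baraglia, \emph{Equivariant Seiberg-Witten theory}, arXiv:2406.00642.

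\bibitem{Ba2} D. Baraglia, \emph{Exotic embedded surfaces and involutions from Real Seiberg-Witten theory}, arXiv:2504.00281.

\bibitem{BK} D. Baraglia and H. Konno, \emph{On the Bauer-Furuta and Seiberg-Witten invariants of families of 4-manifolds}, J. Topol. 15 (2022); arXiv:1903.01649.

\bibitem{BHPV} W. Barth, K. Hulek, C. Peters and A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem{Bau} S. Bauer, \emph{A stable cohomotopy refinement of Seiberg-Witten invariants: II}, Invent. Math. 155 (2004).

\bibitem{BF} S. Bauer and M. Furuta, \emph{A stable cohomotopy refinement of Seiberg-Witten invariants: I}, Invent. Math. 155 (2004).

\bibitem{Bi} O. Biquard, \emph{Les \'equations de Seiberg-Witten sur une surface complexe non k\"ahl\'erienne}, Comm. Anal. Geom. 6 (1998).

\bibitem{Br} R. Brussee, \emph{The canonical class and the $C^\infty$ properties of K\"ahler surfaces}, New York J. Math. 2 (1996).

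\bibitem{Ce} J. Celeste, \emph{The families Seiberg-Witten invariants of smooth families of K\"ahler surfaces}, arXiv:2208.08700.

\bibitem{CK} H.-L. Chang and Y.-H. Kiem, \emph{Poincar\'e invariants are Seiberg-Witten invariants}, Geom. Topol. 17 (2013); arXiv:1205.0848.

\bibitem{Do} S. K. Donaldson, \emph{The Seiberg-Witten equations and 4-manifold topology}, Bull. Amer. Math. Soc. 33 (1996).

\bibitem{Du} M. D\"urr, \emph{Witten triples and the Seiberg-Witten equations on a complex surface}.

\bibitem{DKO} M. D\"urr, A. Kabanov and Ch. Okonek, \emph{Poincar\'e invariants}, Topology 46 (2007); arXiv:math/0408131.

\bibitem{FM} R. Friedman and J. Morgan, \emph{Obstruction bundles, semiregularity, and Seiberg-Witten invariants}, Comm. Anal. Geom. 7 (1999).

\bibitem{Fuj} A. Fujiki, \emph{Projectivity of the space of divisors on a normal compact complex space}, Publ. RIMS 18 (1982), 1163--1173.

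\bibitem{Ful} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem{Fur} M. Furuta, \emph{Monopole equation and the $11/8$-conjecture}, Math. Res. Lett. 8 (2001).

\bibitem{Ga} P. Gauduchon, \emph{Le th\'eor\`eme de l'excentricit\'e nulle}, C. R. Acad. Sci. Paris 285 (1977).

\bibitem{GhT} A. Gholampour and R. P. Thomas, \emph{Degeneracy loci, virtual cycles and nested Hilbert schemes II}, Compos. Math. 156 (2020).

\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{Jo} J.-P. Jouanolou, \emph{Une suite exacte de Mayer-Vietoris en K-th\'eorie alg\'ebrique}, Lecture Notes in Math. 341, Springer, 1973.

\bibitem{KL} Y.-H. Kiem and J. Li, \emph{Localizing virtual cycles by cosections}, J. Amer. Math. Soc. 26 (2013).

\bibitem{Liu} A.-K. Liu, \emph{The family blowup formula of the family Seiberg-Witten invariants}, arXiv:math/0305294.

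\bibitem{LT} M. L\"ubke and A. Teleman, \emph{The Kobayashi-Hitchin correspondence}, World Scientific, 1995.

\bibitem{MV} F. Morel and V. Voevodsky, \emph{$\mathbb{A}^1$-homotopy theory of schemes}, Publ. Math. IH\'ES 90 (1999).

\bibitem{Mo} J. Morgan, \emph{The Seiberg-Witten equations and applications to the topology of smooth four-manifolds}, Princeton Univ. Press, 1996.

\bibitem{OT1} Ch. Okonek and A. Teleman, \emph{Gauge theoretical equivariant Gromov-Witten invariants and the full Seiberg-Witten invariants of ruled surfaces}, Comm. Math. Phys. 227 (2002); arXiv:math/0102119.

\bibitem{OT2} Ch. Okonek and A. Teleman, \emph{Cohomotopy invariants and the universal cohomotopy invariant jump formula}, arXiv:0704.2615.

\bibitem{Si} B. Siebert, \emph{Virtual fundamental classes, global normal cones and Fulton's canonical classes}, in Frobenius manifolds, Vieweg, 2004.

\bibitem{Sz} M. Szymik, \emph{Characteristic cohomotopy classes for families of 4-manifolds}, Forum Math. 22 (2010).

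\bibitem{Wi} E. Witten, \emph{Monopoles and four-manifolds}, Math. Res. Lett. 1 (1994).

\end{thebibliography}
\end{document}
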